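\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,times,enumerate,a4wide}
\usepackage[T1]{fontenc}
\usepackage[final]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claima}{Claim A}
\newtheorem*{claimb}{Claim B}
\newtheorem*{LNtheorem*}{Luzin--Novikov Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\def\cC{\mathcal C}
\def\bbF{\mathbb F}
\def\bbZ{\mathbb Z}
\def\bB{\mathbf B}
\def\bC{\mathbf C}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
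\newcommand{\Ga}{\Gamma}
\newcommand{\Pw}{\mathcal P(\omega)}
\newcommand{\su}{\subset}
\newcommand{\sm}{\setminus}
\newcommand{\set}{;\ }
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\graph}{\operatorname{graph}}
\newcommand{\maj}{\operatorname*{maj}}

\begin{document}
\title{Turing equivalence and enumeration equivalence are not universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relation of lying in the same double coset of $\SL_3(\bbZ)$ in $\SL_3(\bbZ_2)$ has no Haar measurable reduction to enumeration equivalence. Hence Turing equivalence is not a universal countable Borel equivalence relation. This refutes a conjecture of Kechris and answers a question of Hjorth. We also determine exactly which bounds $\om^\xi$ on the effective Borel classes of graphs give universal equivalence relations, and we prove the first part of Martin's conjecture for countable-to-one Borel functions. The proofs use two commuting actions with spectral gap to correct the errors which accumulate when reductions are composed.
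\end{abstract}

\maketitle

\section{Main results}

This paper deals with the equivalence relations which arise by restricting the class of the graphs in the following classical theorem (see \cite[18.10]{Kechris}).

\begin{LNtheorem*}
If all vertical sections of a Borel set in the product of two Polish spaces are countable, then the set is a countable union of graphs of Borel functions with Borel domains.
\end{LNtheorem*}

Using transfinite Turing jumps, Holick\'y and Zelen\'y \cite{HZ} proved that the class of the set does not control the class of the graphs. We go in the opposite direction. We prescribe the class of the graphs and ask how complicated the equivalence relation formed by all of them is.

Let $\cC=2^\om$ and $\al=\om^\xi$, where $\xi$ is a recursive ordinal. For $y,z\in\cC$ we write $y\equiv_{<\al}z$ if $y\le_T z^{(\be)}$ and $z\le_T y^{(\be)}$ for some $\be<\al$. Thus $\equiv_{<1}$ is Turing equivalence $\equiv_T$, and $\equiv_{<\om}$ is arithmetic equivalence. For $\xi\ge1$, the relation $\equiv_{<\al}$ identifies two points if each is the image of the other under a function of effective Borel class less than $\al$. We consider also hyperarithmetic equivalence $\equiv_h$ on $\cC$ and enumeration equivalence $\equiv_e$ on $\Pw$ (see Section~\ref{S:background}).

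A mapping $f$ is a \emph{homomorphism} of an equivalence relation $E$ to an equivalence relation $E'$ if $x\mathrel{E}y$ implies $f(x)\mathrel{E'}f(y)$. It is a \emph{reduction} if the converse implication holds too. An equivalence relation is called \emph{countable} if its classes are countable. A countable Borel equivalence relation is \emph{universal} if every countable Borel equivalence relation has a Borel reduction to it. It is \emph{weakly universal} if every such relation has a countable-to-one Borel homomorphism to it. See \cite{Kechris-CBER} for the general theory.

The relations $\equiv_{<\al}$ and $\equiv_e$ are weakly universal. Kechris conjectured that $\equiv_T$ is universal (see \cite{DK,MSS}). Hjorth asked whether a countable Borel equivalence relation which contains a universal one must be universal (see \cite{Thomas,MSS}). Both problems have a negative solution, and one explicit relation is responsible for this.

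Let $\Ga=\SL_3(\bbZ)$ and $K=\SL_3(\bbZ_2)$, where $\bbZ_2$ is the ring of $2$-adic integers. Let $\mu$ be the Haar probability measure on $K$, and put
\[
x\mathrel{R}y\ \Leftrightarrow\ y\in\Ga x\Ga,\qquad x,y\in K.
\]

\begin{theorem}\label{T:main}
Let $B\su K$ be a Borel set with $\mu(B)=1$. Then there is no $\mu$-measurable reduction of $R|B$ to enumeration equivalence.
\end{theorem}

\begin{corollary}\label{C:Turing}
Theorem~\ref{T:main} holds also for Turing equivalence and for hyperarithmetic equivalence. In particular, neither $\equiv_T$ nor $\equiv_e$ is universal, and no universal countable Borel equivalence relation is Borel reducible to $\equiv_h$.
\end{corollary}

\begin{corollary}\label{C:Hjorth}\hfil
\begin{enumerate}[\upshape (a)]
\item Every countable Borel equivalence relation is contained in a countable Borel equivalence relation on the same space which is not universal.
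\item There are continuum many weakly universal countable Borel equivalence relations none of which is Borel reducible to another one.
\end{enumerate}
\end{corollary}

The next theorem settles the question of universality for all the relations $\equiv_{<\al}$. The answer does not depend monotonically on the bound $\al$.

\begin{theorem}\label{T:levels}
Let $\xi$ be a recursive ordinal. Then $\equiv_{<\om^\xi}$ is universal if and only if $\xi$ is a successor ordinal.
\end{theorem}

Our contribution is the ``only if'' part. The ``if'' part is due to Slaman and Steel for $\xi=1$ (see \cite{MSS}) and to Marks \cite{Marks} in general.

A \emph{cone} is a set of the form $\{y\in\cC\set p\le_T y\}$. The first part of Martin's conjecture, for Borel functions, says that a Borel homomorphism $f$ of $\equiv_T$ to $\equiv_T$ either has constant degree on a cone or satisfies $y\le_T f(y)$ on a cone. We prove it for countable-to-one functions, and hence for all functions which are injective on degrees.

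\begin{theorem}\label{T:Martin}
Let $f\colon\cC\to\cC$ be a countable-to-one Borel homomorphism of $\equiv_T$ to $\equiv_T$. Then $y\le_T f(y)$ for all $y$ in some cone.
\end{theorem}

\begin{corollary}\label{C:cones}\hfil
\begin{enumerate}[\upshape (a)]
\item The disjoint union of two copies of $\equiv_T$ is not Borel reducible to $\equiv_T$.
\item Let $E$ be a countable Borel equivalence relation on $Y$ and $\nu$ be a Borel probability measure on $Y$. Then there is an $E$-invariant Borel set $Y_0$ with $\nu(Y_0)=1$ such that $E|Y_0$ is not weakly universal.
\end{enumerate}
\end{corollary}

The closest earlier results known to us assume either Martin's conjecture or some regularity of the homomorphism. Martin's conjecture implies that $\equiv_T$ is not universal (see \cite{DK}). Thomas \cite{Thomas} derived from it that there are uncountably many weakly universal relations up to Borel bireducibility, and that weak universality always concentrates on a null set. Slaman and Steel \cite{SS} proved the first part of the conjecture for \emph{uniform} homomorphisms, i.e., those for which indices witnessing $f(y)\equiv_T f(z)$ depend only on indices witnessing $y\equiv_T z$. Lutz and Siskind \cite{LS} proved it for order-preserving and for measure-preserving functions. Montalb\'an, Reimann, and Slaman showed that $\equiv_T$ is not universal with respect to uniform reductions (see \cite{MSS}), and Marks \cite{Marks} proved the corresponding uniform version of Theorem~\ref{T:levels}.

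Our main tool, Proposition~\ref{P:uniform}, says that for certain measure preserving actions a sufficient amount of uniformity holds automatically. Controlling a group by the spectral gap of a commuting group is an idea of Popa \cite{Popa-gap}. We combine it with the repeated majority votes of von Neumann \cite{vN}. The decoding in Section~\ref{S:decoding} is modelled on the self-correction of linear functions by Blum, Luby, and Rubinfeld \cite{BLR}.

Section~\ref{S:proofs} states three propositions and derives the main results from them. Section~\ref{S:background} collects facts on enumeration operators and on averages. The propositions are proved in Sections~\ref{S:construction}, \ref{S:translations}, and \ref{S:decoding}.

\begin{remark}
The proof composes finitely many reductions an unbounded number of times within a single computation. This is possible for Turing reductions, but unbounded iteration of arithmetic reductions needs $\om$ jumps. This accounts for the two cases in Theorem~\ref{T:levels}. We do not prove Martin's conjecture for Borel functions in full.
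\end{remark}

\section{Proof of the main results}\label{S:proofs}

\begin{notation}
A \emph{list} in a group $G$ is a nonempty finite sequence of elements of $G$. Sums over a list and proportions of its entries are counted with multiplicities. Let $G$ act on a standard probability space $(X,\mu)$ by measure preserving Borel bijections. For a list $C$ in $G$ we put
\[
P_C\ph(x)=\frac1{|C|}\sum_{c\in C}\ph(c\cdot x),\qquad \ph\in L^2(\mu).
\]
We denote by $\|C\|$ the norm of $P_C$ on the space $L^2_0(\mu)$ of functions with zero integral.
\end{notation}

\begin{definition}
A \emph{double action} on $(X,\mu)$ consists of two commuting measure preserving Borel actions of finitely generated groups $G_0$ and $G_1$ with solvable word problems, such that each $G_i$ contains a list $S_i$ with $\|S_i\|<1$. We treat $G_0$ and $G_1$ as disjoint sets.

If a measurable mapping $F\colon X\to\Pw$ is given, $g\in G_0\cup G_1$, and $H$ is an enumeration operator, we put
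\[
\Err(H,g)=\{x\in X\set H(F(x))\ne F(g\cdot x)\}.
\]
\end{definition}

The next proposition is proved in Section~\ref{S:construction}. The point is that the set $A$ depends neither on $g$ nor on $j$.

\begin{proposition}\label{P:uniform}
Let a double action on $(X,\mu)$ and $\de\in(0,1/20]$ be given. Then there are a finite set $Q\su G_0\cup G_1$ and $\ep>0$ with the following property. Let $F\colon X\to\Pw$ be measurable, and suppose that for every $q\in Q$ there is an enumeration operator $h_q$ with $\mu(\Err(h_q,q))\le\ep$. Then there are a measurable set $A$ with $\mu(A)\ge1-\de$ and a recursive family of enumeration operators $H_{g,j}$, $g\in G_0$, $j\in\om$, such that
\[
\mu\bigl(\Err(H_{g,j},g)\cap A\cap g^{-1}\cdot A\bigr)\le2^{-j}.
\]
\end{proposition}

We apply it to two double actions, which are verified to be such in Lemma~\ref{L:gap}.

\begin{notation}\label{N:actions}\hfil
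\begin{enumerate}[(a)]
\item Let $G_0$ and $G_1$ be copies of $\Ga$. They act on $(K,\mu)$ by $g\cdot x=gx$ for $g\in G_0$ and by $g\cdot x=xg^{-1}$ for $g\in G_1$. We call $\si\in K$ \emph{recursive} if $k\mapsto\si\bmod2^k$ is recursive.

\item Let $\bbF$ be the free group on $a,b$, and let $M=(\bbZ/2\bbZ)^{\bbF\times\bbF}$ carry its Haar probability measure. The free group $G_0$ on $a,b,\theta$ acts on $M$ by
\[
(g\cdot x)(u,v)=x(ug,v)\ \text{ for }g\in\bbF,\qquad
(\theta\cdot x)(u,v)=
\begin{cases}
x(u,v)+x(1,v)&\text{if }u\ne1,\\
x(1,v)&\text{if }u=1.
\end{cases}
\]
Another copy $G_1$ of $\bbF$ acts by $(g\cdot x)(u,v)=x(u,vg)$.
\end{enumerate}
\end{notation}

The following two statements are proved in Sections~\ref{S:translations} and \ref{S:decoding}, respectively.

\begin{proposition}\label{P:translations}
For the double action on $K$ there are a finite set $Q\su G_0\cup G_1$ and $\ep_0>0$ with the following property. Let $F\colon K\to\Pw$ be measurable and
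\[
\mu\{x\in K\set F(q\cdot x)\le_e F(x)\}\ge1-\ep_0\quad\text{for every }q\in Q.
\]
Then $\mu\{x\in K\set F(\si x)\equiv_e F(x)\}\ge9/10$ for every recursive $\si\in K$.
\end{proposition}

\begin{proposition}\label{P:column}
Let $f\colon M\to\cC$ be a countable-to-one Borel mapping such that $f(g\cdot x)\equiv_T f(x)$ for all $x\in M$ and $g\in G_0\cup G_1$. Then the function $u\mapsto x(u,1)$ is recursive in $f(x)$ for almost every $x\in M$.
\end{proposition}

We need two more simple observations. We write $I$ for the identity matrix and $e_{ij}$ for the matrix units.

\begin{lemma}\label{L:null}
The action of $\Ga\times\Ga$ on $K$ is free on a conull invariant Borel set $K'$. The element $\si_0=I+\frac13e_{12}$ of $K$ is recursive, and $\si_0x\notin\Ga x\Ga$ for almost every $x$.
\end{lemma}

\begin{proof}
Clearly $\si_0$ is recursive and $\si_0\notin\Ga$. So it suffices to show that $\{x\in K\set\tau x=xh\}$ is null for all $\tau\in K\sm\{I\}$ and $h\in\Ga$. This set is empty or a coset of the centralizer of $\tau$. If the centralizer had positive measure, it would be open, and it would contain the matrices $I+2^ke_{ij}$, $i\ne j$, for some $k$. Then $\tau=\lambda I$ with $\lambda^3=1$. As $\lambda^2+\lambda+1$ is odd, we would get $\lambda=1$.
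\end{proof}

\begin{lemma}\label{L:iota}
Every countable Borel equivalence relation $E$ on a standard Borel space $Y$ has an injective Borel homomorphism $\iota$ to $\equiv_T$.
\end{lemma}

\begin{proof}
This is well known. We may assume that $Y$ is a Borel subset of $\cC$. By the Feldman--Moore theorem (see \cite{Kechris-CBER}), $E$ is induced by a Borel action of the free group $G$ on countably many generators. Put $\iota(y)=(g\cdot y)_{g\in G}$ and identify $\cC^G$ with $\cC$ recursively. Equivalent points have images which differ by a recursive permutation of coordinates.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{T:main}}]
Suppose that $F$ is such a reduction, and extend it by $F(x)=\emptyset$ for $x\notin B$. For each $q\in G_0\cup G_1$ we have $F(q\cdot x)\equiv_e F(x)$ almost everywhere. By Proposition~\ref{P:translations}, the set of $x$ with $x,\si_0x\in B$ and $F(\si_0x)\equiv_e F(x)$ has positive measure. All these $x$ satisfy $\si_0x\in\Ga x\Ga$, which contradicts Lemma~\ref{L:null}.
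\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{C:Turing}}]
It is enough to find universally measurable reductions of $\equiv_T$ and of $\equiv_h$ to $\equiv_e$. For $\equiv_T$ we take $y\mapsto\graph y$, see Fact~\ref{F:operators}(a).

For $\equiv_h$ we take the hyperjump $y\mapsto\mathcal O^y$. It is universally measurable because the sets $\{y\set n\in\mathcal O^y\}$ are coanalytic. Recall that $\mathcal O^y$ is a many-one complete $\Pi^1_1(y)$ subset of $\om$ (see \cite{Sacks}). If $y\le_h z$, then $\mathcal O^y$ is $\Pi^1_1(z)$, and so $\mathcal O^y\le_e\mathcal O^z$. Conversely, if $\mathcal O^y\le_e\mathcal O^z$, then $\mathcal O^y$ is $\Pi^1_1(z)$, since this class is closed under number quantifiers. Hence $y$ and its complement are $\Pi^1_1(z)$, i.e., $y\le_h z$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{C:Hjorth}}]
(a) Given $E$, take $\iota$ from Lemma~\ref{L:iota}. The relation $\iota(y)\equiv_T\iota(z)$ is a countable Borel equivalence relation containing $E$. It is Borel reducible to $\equiv_T$, so it is not universal.

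\medskip\noindent
(b) We use superrigidity in the manner of \cite{Thomas}. Fix an almost disjoint family of continuum many infinite sets $s$ of primes greater than $3$. Put $\Lambda_s=\Ga\times\bigoplus_{p\in s}\bbZ/p\bbZ$. Let $T_s$ be the orbit equivalence relation on the free part of the Bernoulli shift $2^{\Lambda_s}$, equipped with the uniform product measure. The relation $R_s=(R|K')\times T_s$ is induced by a free ergodic action of $\Ga\times\Ga\times\Lambda_s$. The disjoint union $E_s$ of $\equiv_T$ and $R_s$ is weakly universal by Lemma~\ref{L:iota}.

Suppose that $s\ne t$ and that $R_s$ has a Borel reduction to $E_t$. By ergodicity, almost all points are mapped into the same summand of $E_t$. By Fubini's theorem and Corollary~\ref{C:Turing}, this summand is not $\equiv_T$. Fixing a suitable first coordinate, we thus get a Borel reduction $f$ of $T_s$, restricted to a conull invariant set, to $R_t$.

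Popa's theorem \cite{Popa-cocycle} says that if a countable group has an infinite normal subgroup with property (T), then every measurable cocycle of its Bernoulli shift into a countable group is cohomologous to a group homomorphism. Therefore, after changing $f$ within $R_t$-classes, we have $f(g\cdot u)=\pi(g)\cdot f(u)$ almost everywhere for a homomorphism $\pi\colon\Lambda_s\to\Ga\times\Ga\times\Lambda_t$. The latter group has no element of order $p$ for $p\in s\sm t$. So the kernel of $\pi$ is infinite, and hence it acts ergodically on $2^{\Lambda_s}$. Thus $f$ is constant almost everywhere, which is impossible for a reduction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{T:levels}}]
Put $\al=\om^\xi$. Marks \cite{Marks} proved that $\equiv_{<\al}$ is universal whenever $\al=\be\cdot\om$ for some $\be<\al$. This covers successor ordinals $\xi$.

Let $\xi$ be zero or a limit ordinal. Then $\be\cdot\om<\al$ for every $\be<\al$. Suppose that $f$ is a Borel reduction of $R$ to $\equiv_{<\al}$. Take $Q$ and $\ep_0$ from Proposition~\ref{P:translations}. Since $Q$ is finite and $\al$ is countable, there is $\be<\al$ such that
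\[
\mu\{x\in K\set f(q\cdot x)\le_T f(x)^{(\be)}\}\ge1-\ep_0\quad\text{for every }q\in Q.
\]
Put $\gamma=\be\cdot\om$. As $\be+\gamma=\gamma$, the relation $y\le_T z^{(\be)}$ implies $y^{(\gamma)}\le_T(z^{(\be)})^{(\gamma)}\equiv_T z^{(\gamma)}$. Hence Proposition~\ref{P:translations} applies to $F(x)=\graph f(x)^{(\gamma)}$. On a set of positive measure we get $f(\si_0x)^{(\gamma)}\equiv_T f(x)^{(\gamma)}$, and so $f(\si_0x)\equiv_{<\al}f(x)$. This contradicts Lemma~\ref{L:null}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{T:Martin}}]
Fix $p\in\cC$. Identify $M$ with $\cC$ by a recursive bijection of $\bbF\times\bbF$ onto $\om$ which maps $\bbF\times\{1\}$ onto the even numbers. The groups $G_0$ and $G_1$ act by recursive homeomorphisms, so $z\mapsto f(p\oplus z)$ satisfies the assumptions of Proposition~\ref{P:column}. Thus $f(p\oplus z)$ computes the even coordinates of $z$ for almost every $z$. Another identification gives the same for the odd coordinates. Hence $z\le_T f(p\oplus z)$ for almost every $z$.

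The coordinatewise addition $z\mapsto z+p$ modulo $2$ preserves the measure. Therefore also
\[
z+p\le_T f\bigl(p\oplus(z+p)\bigr)\equiv_T f(p\oplus z)
\]
for almost every $z$. Consequently $p\oplus z\le_T f(p\oplus z)$ for some $z$.

We have shown that the $\equiv_T$-invariant Borel set $\{y\set y\le_T f(y)\}$ meets every cone. By Martin's cone theorem and Borel determinacy (\cite{Martin-cone,Martin-Borel}), every such set contains a cone.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{C:cones}}]
(a) Such a reduction would give two countable-to-one Borel homomorphisms of $\equiv_T$ to $\equiv_T$ whose ranges have disjoint $\equiv_T$-saturations. The saturations are Borel by the Luzin--Novikov theorem, and they meet every cone by Theorem~\ref{T:Martin}. So both contain a cone. This is impossible, since any two cones intersect.

\medskip\noindent
(b) Take $\iota$ from Lemma~\ref{L:iota}. Each $\iota(y)$ computes only countably many points. By Fubini's theorem there is $p\in\cC$ for which the invariant Borel set $Y_0=\{y\in Y\set p\not\le_T\iota(y)\}$ has $\nu$-measure one. If $f$ were a countable-to-one Borel homomorphism of $\equiv_T$ to $E|Y_0$, then $\iota\circ f$ would contradict Theorem~\ref{T:Martin}.
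\end{proof}

\section{Enumeration operators and averages}\label{S:background}

An \emph{enumeration operator} is a mapping $H\colon\Pw\to\Pw$ of the form
\[
H(Y)=\{n\in\om\set(n,D)\in W\text{ for some finite }D\su Y\},
\]
where $W$ is a recursively enumerable set. We write $\Psi_e$ for the operator given by the $e$-th such set. A family of operators is \emph{recursive} if their indices are given by a recursive function. We write $Z\le_e Y$ if $Z=\Psi_e(Y)$ for some $e$, and $Z\equiv_e Y$ if moreover $Y\le_e Z$. Graphs of finite and infinite sequences are regarded as subsets of $\om$ by means of a recursive pairing. The following facts are immediate from the definitions (cf. \cite{Rogers}).

\begin{fact}\label{F:operators}\hfil
\begin{enumerate}[(a)]
\item For $y,z\in\cC$ we have $y\le_T z$ if and only if $\graph y\le_e\graph z$.
\item Sets with a finite symmetric difference are enumeration equivalent.
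\item The composition of two enumeration operators is an enumeration operator. So is the \emph{majority} of enumeration operators $H_1,\dots,H_m$, defined by
\[
\Bigl(\maj_{i\le m}H_i\Bigr)(Y)=\{n\in\om\set n\in H_i(Y)\text{ for more than }m/2\text{ indices }i\}.
\]
Both operations are recursive in the indices.
\item If $H_i(Y)=Z$ for more than $m/2$ indices $i$, then $(\maj_{i\le m}H_i)(Y)=Z$.
\end{enumerate}
\end{fact}

For a list $S$, we denote by $S^n$ the list of all $|S|^n$ products of $n$ entries of $S$. Then $P_{S^n}=(P_S)^n$, and so $\|S^n\|\le\|S\|^n$.

\begin{lemma}[sampling]\label{L:sampling}
Let $C$ be a list and $D$ be a measurable set with $\mu(D)\le1/20$. Then the set of all $x$ such that $c\cdot x\in D$ for at least $1/10$ of the entries $c\in C$ has measure at most $20\|C\|^2$.
\end{lemma}

\begin{proof}
On this set we have $P_C(\one_D-\mu(D))\ge1/20$. Since $\|\one_D-\mu(D)\|_2^2\le\mu(D)$, Chebyshev's inequality bounds its measure by $400\|C\|^2\mu(D)$.
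\end{proof}

\begin{lemma}\label{L:gap}
Both pairs of actions from Notation~\ref{N:actions} are double actions. For $S_0$ and $S_1$ we may take any symmetric generating list containing the identity in case {\upshape(a)}, and the list $(a,a^2,ab)$ in case {\upshape(b)}.
\end{lemma}

\begin{proof}
In both cases the two actions commute and preserve the Haar measure. If a list $S$ contains the identity and $\|S\|=1$, then, by uniform convexity, $L^2_0(\mu)$ has almost invariant unit vectors for the group generated by $S$.

In case (a) the group $\Ga$ is dense in $K$, since $\SL_3(\bbZ/2^k\bbZ)$ is generated by elementary matrices. So neither action has a nonzero invariant vector in $L^2_0(\mu)$. As $\Ga$ has Kazhdan's property (T) (see \cite{BHV}), there are no almost invariant vectors either.

In case (b) each of the two copies of $\bbF$ permutes the nontrivial characters of $M$ freely, because $\bbF$ is torsion-free. So $L^2_0$ is a multiple of the regular representation of $\bbF$. It has no almost invariant vectors, as $\bbF$ is not amenable (see \cite{BHV}). Thus $\|(a,a^2,ab)\|=\|(1,a,b)\|<1$.
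\end{proof}

\section{Construction of \texorpdfstring{$H_{g,j}$}{the operators}}\label{S:construction}

We first describe the idea. If we compute $F(g\cdot x)$ from $F(x)$ by composing the given operators along a word for $g$, the errors add up. However, $g=c^{-1}gc$ for every $c$ in the other group. So we may move to $c\cdot x$, apply $g$ there, move back, and take the majority over $c$. By the spectral gap, an error made in the middle step is almost always outvoted. What remains are errors at the two endpoints, and these do not accumulate. We then use each group in turn to improve the operators for the other one. The additional sets of bad endpoints have summable measures.

We fix a double action on $(X,\mu)$. In the next definition and lemma, $F\colon X\to\Pw$ is any measurable mapping.

\begin{definition}
A \emph{relay in $G_i$} is a system $\bC=\bigl(C,(U_c)_{c\in C},(V_c)_{c\in C}\bigr)$, where $C$ is a list in $G_i$ and $U_c,V_c$ are enumeration operators. An entry $c\in C$ \emph{works at} $x$ if
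\[
U_c(F(x))=F(c\cdot x)\quad\text{and}\quad V_c(F(c\cdot x))=F(x).
\]
Let $A(\bC)$ be the set of all $x$ at which more than $4/5$ of the entries work. For an enumeration operator $H$ we put
\[
\bC[H]=\maj_{c\in C}\,(V_c\circ H\circ U_c).
\]
\end{definition}

\begin{lemma}[correction of errors]\label{L:correction}
Let $\bC$ be a relay in $G_i$, $g\in G_{1-i}$, and $\mu(\Err(H,g))\le1/20$. Then
\[
\mu\bigl(\Err(\bC[H],g)\cap A(\bC)\cap g^{-1}\cdot A(\bC)\bigr)\le20\|C\|^2.
\]
\end{lemma}

\begin{proof}
Let $x$ and $g\cdot x$ belong to $A(\bC)$. Suppose that $c\cdot x\in\Err(H,g)$ for fewer than $1/10$ of the entries $c\in C$. By Lemma~\ref{L:sampling}, this excludes a set of measure at most $20\|C\|^2$.

The proportion of the entries $c$ which work at $x$, work at $g\cdot x$, and satisfy $c\cdot x\notin\Err(H,g)$ is greater than $1-\frac15-\frac15-\frac1{10}=\frac12$. Since the two actions commute, each such $c$ satisfies
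\[
V_c\bigl(H(U_c(F(x)))\bigr)=V_c\bigl(F(g\cdot(c\cdot x))\bigr)=V_c\bigl(F(c\cdot(g\cdot x))\bigr)=F(g\cdot x).
\]
By Fact~\ref{F:operators}(d), $x\notin\Err(\bC[H],g)$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{P:uniform}}]
Fix a rational $\eta$ with $0<\eta\le\de/50$, and put $\ep=\eta/10$. For $i=0,1$ let $B_i$ be a power of $S_i$ with $20\|B_i\|^2\le\eta$. Let $Q$ consist of finite generating sets of $G_0$ and $G_1$, the entries of $B_0$ and $B_1$, and the inverses of all these elements.

Let $F$ and $h_q$, $q\in Q$, be as in the statement. Let $\bB_i$ be the relay with the list $B_i$ and with $U_c=h_c$, $V_c=h_{c^{-1}}$. Each entry works outside a set of measure at most $2\ep$. So Markov's inequality gives
\begin{equation}\label{E:base}
\mu(X\sm A(\bB_i))\le10\ep=\eta.
\end{equation}

\begin{claima}
There is a recursive family of enumeration operators $H_g$, $g\in G_0\cup G_1$, with $\mu(\Err(H_g,g))\le3\eta$.
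\end{claima}

\begin{proof}[Proof of Claim A]
It suffices to define $H_w$ for words $w$ in the generators of $G_i$ and their inverses, and to choose a word for each $g$ recursively. For the empty word we take the identity. For a letter $t$ we put
\[
H_{tw}=\bB_{1-i}[h_t\circ H_w].
\]
This family is recursive by Fact~\ref{F:operators}(c). Suppose that the estimate holds for $w$. The set $\Err(h_t\circ H_w,tw)$ is contained in $\Err(H_w,w)\cup w^{-1}\cdot\Err(h_t,t)$, so its measure is at most $3\eta+\ep\le1/20$. By Lemma~\ref{L:correction} and \eqref{E:base},
\[
\mu(\Err(H_{tw},tw))\le20\|B_{1-i}\|^2+2\eta\le3\eta.\qedhere
\]
\end{proof}

Put $C_0=B_1$. Using a rational upper bound less than $1$ for $\|S_0\|$ and $\|S_1\|$, we find a recursive sequence of lists $C_j$ such that $C_j$ is in $G_1$ for even $j$, $C_j$ is in $G_0$ for odd $j$, and
\[
20\|C_j\|^2\le2^{-j}\eta.
\]
We define relays $\bC_j$ with the lists $C_j$ by recursion. Let $\bC_0=\bB_1$, and let the operators of $\bC_{j+1}$ be
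\[
U_c=\bC_j[H_c],\qquad V_c=\bC_j[H_{c^{-1}}],\qquad c\in C_{j+1}.
\]
Put $A_j=A(\bC_j)$. If $g$ belongs to the group which does not contain $C_j$, then Claim~A and Lemma~\ref{L:correction} give
\begin{equation}\label{E:pair}
\mu\bigl(\Err(\bC_j[H_g],g)\cap A_j\cap g^{-1}\cdot A_j\bigr)\le2^{-j}\eta.
\end{equation}

\begin{claimb}
If $\mu(X\sm A_j)\le1/20$, then $\mu(A_j\sm A_{j+1})\le21\cdot2^{-j}\eta$.
\end{claimb}

\begin{proof}[Proof of Claim B]
For $c\in C_{j+1}$ let $N_c$ be the set of all $x\in A_j\cap c^{-1}\cdot A_j$ at which the entry $c$ of $\bC_{j+1}$ does not work. Applying \eqref{E:pair} to $c$ and to $c^{-1}$, we get $\mu(N_c)\le2\cdot2^{-j}\eta$.

Let $x\in A_j\sm A_{j+1}$. At least $1/5$ of the entries $c\in C_{j+1}$ do not work at $x$, and each of them satisfies $c\cdot x\notin A_j$ or $x\in N_c$. So one of these two conditions holds for at least $1/10$ of the entries. By Lemma~\ref{L:sampling}, this happens for the first condition on a set of measure at most $20\|C_{j+1}\|^2\le2^{-j}\eta$. By Markov's inequality, it happens for the second condition on a set of measure at most $20\cdot2^{-j}\eta$.
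\end{proof}

By \eqref{E:base}, Claim~B, and induction on $j$,
\[
\mu\Bigl(X\sm\bigcap_{l\le j}A_l\Bigr)\le\eta+21\eta\sum_{l<j}2^{-l}\le43\eta\le\de\le\frac1{20}.
\]
Thus $A=\bigcap_{j\in\om}A_j$ satisfies $\mu(A)\ge1-\de$. For $g\in G_0$ we put $H_{g,j}=\bC_{2j}[H_g]$. This family is recursive by Fact~\ref{F:operators}(c), and \eqref{E:pair} gives the required estimate.
\end{proof}

\section{Recursive translations}\label{S:translations}

We work with the double action on $K$. Let $K_k$ be the normal open subgroup of all matrices congruent to $I$ modulo $2^k$. Let $\mathbb E_k\ph(x)$ be the mean of $\ph$ over the coset $xK_k=K_kx$.

We want to recover $F(\si x)$ from the sets $F(gx)$, where $g\in\Ga$ is close to $\si$. We have no bound on how close $g$ has to be. Instead we enumerate $n$ as soon as, at some scale $k$, all but a proportion $2^{-n}$ of a sample from $\si K_k$ vote for it. The next lemma provides the samples.

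\begin{lemma}\label{L:cosets}
Let $\si\in K$ be recursive. Then there is a recursive sequence of lists $D_k$ in $G_0$ such that
\[
\bigl\|P_{D_k}\ph-(\mathbb E_k\ph)(\si\,\cdot)\bigr\|_2\le4^{-k}\|\ph\|_2\quad\text{for every }\ph\in L^2(\mu).
\]
\end{lemma}

\begin{proof}
Let $S$ be a symmetric list in $G_0$ with $\|S\|\le r$ for a rational $r<1$. By the Peter--Weyl theorem, every unitary representation of $K$ is a sum of irreducible ones, and each nontrivial irreducible one occurs in $L^2_0(\mu)$. So, in every unitary representation of $K$, the average over $S^n$ differs from the average over $K$ by at most $r^n$ in operator norm.

Fix $k$ and put $d=[K:K_k]$. We use the diagonal action of $K$ on $K\times(K/K_k)$ by left multiplication, with the counting measure on the second factor. Put $\Phi(x,v)=\ph(x)$ if $v=\si K_k$, and $\Phi(x,v)=0$ otherwise. Then $\|\Phi\|_2=\|\ph\|_2$. Restricting the two averages of $\Phi$ to $v=K_k$, we get
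\begin{equation}\label{E:coset}
\Bigl\|\frac1{|S^n|}\sum_{g\in S^n,\ g\in\si K_k}\ph(g\,\cdot)-\frac1d(\mathbb E_k\ph)(\si\,\cdot)\Bigr\|_2\le r^n\|\ph\|_2.
\end{equation}
Take the least $n$ with $2dr^n\le4^{-k}$. Let $D_k$ consist of the entries of $S^n$ which lie in $\si K_k$, and let $\rho=|D_k|/|S^n|$. For $\ph=1$, \eqref{E:coset} gives $|d\rho-1|\le dr^n<1$. In particular, $D_k$ is nonempty. The first term in \eqref{E:coset} is $\rho P_{D_k}\ph$, and hence
\[
\bigl\|P_{D_k}\ph-(\mathbb E_k\ph)(\si\,\cdot)\bigr\|_2\le|1-d\rho|\,\|\ph\|_2+dr^n\|\ph\|_2\le4^{-k}\|\ph\|_2.\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{P:translations}}]
Take $Q$ and $\ep$ from Proposition~\ref{P:uniform} for $\de=1/20$, and put $\ep_0=\ep/2$. Let $F$ be as in the statement.

\medskip\noindent
\emph{Step 1: one operator for each $q\in Q$.}
Let $e_q(x)$ be the least $e$ with $\Psi_e(F(x))=F(q\cdot x)$, and let $e_q(x)=0$ if there is none. These functions are measurable. So there are $l\in\om$ and functions $e'_q\colon K/K_l\to\om$, $q\in Q$, such that $e_q(x)=e'_q(xK_l)$ outside a set of measure at most $\ep/2$. Identify $K/K_l$ with a finite subset of $\om$ and put
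\[
\widetilde F(x)=F(x)\oplus\{xK_l\}.
\]
Then $\widetilde F(x)\equiv_e F(x)$ for every $x$. Since $K_l$ is normal, both groups act on $K/K_l$. The formula
\[
h_q(Y\oplus T)=\bigcup_{v\in T\cap(K/K_l)}\Psi_{e'_q(v)}(Y)\oplus\{q\cdot v\}
\]
defines an enumeration operator. It maps $\widetilde F(x)$ to $\widetilde F(q\cdot x)$ outside a set of measure at most $\ep$. Replacing $F$ by $\widetilde F$, we may therefore apply Proposition~\ref{P:uniform}. Let $A$ and $H_{g,j}$ be the resulting set and operators.

\medskip\noindent
\emph{Step 2: typical points.}
Fix a recursive $\si$, and take $D_k$ from Lemma~\ref{L:cosets}. For $n\in\om$ put
\[
Z_n^0=\{z\in A\set n\notin F(z)\},\qquad Z_n^1=\{z\in A\set n\in F(z)\}.
\]
We claim that almost every $x\in A$ has the following properties.
\begin{enumerate}[(i)]
\item For all sufficiently large $k$, the proportion of $g\in D_k$ with $gx\in A$ and $x\in\Err(H_{g,2k},g)$ is at most $2^{-k}$.
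\item For all sufficiently large $k$, all $n\le k$, and $i=0,1$, we have $\bigl|P_{D_k}\one_{Z_n^i}(x)-\mathbb E_k\one_{Z_n^i}(\si x)\bigr|\le2^{-k}$.
\item For every $n$, if $\si x\in Z_n^1$, then $\lim_{k\to\infty}\mathbb E_k\one_{Z_n^1}(\si x)=1$.
\item For all sufficiently large $n$, if $\si x\in Z_n^0$, then $\mathbb E_k\one_{Z_n^0}(\si x)>3\cdot2^{-n}$ for every $k$.
\end{enumerate}
By Markov's inequality, the condition in (i) fails for a given $k$ on a subset of $A$ of measure at most $4^{-k}/2^{-k}=2^{-k}$. By Lemma~\ref{L:cosets} and Chebyshev's inequality, the condition in (ii) fails for a given $k$ on a set of measure at most $2(k+1)4^{-k}$. So (i) and (ii) follow from the Borel--Cantelli lemma. The martingale convergence theorem gives (iii).

To prove (iv), consider the cosets of the groups $K_k$ in which $Z_n^0$ has relative measure at most $3\cdot2^{-n}$. The maximal ones among them are pairwise disjoint and cover the others. So all of them together cover a part of $Z_n^0$ of measure at most $3\cdot2^{-n}$. The Borel--Cantelli lemma applies again.

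\medskip\noindent
\emph{Step 3: the reduction.}
We define an enumeration operator $\Psi$ by
\[
n\in\Psi(Y)\ \Leftrightarrow\ \exists k\ge n\colon\ n\in H_{g,2k}(Y)\text{ for a proportion at least }1-2^{-n}\text{ of }g\in D_k.
\]
Let $x\in A\cap\si^{-1}A$ satisfy (i)--(iv). By (i) and (ii), for all sufficiently large $k$, all $n\le k$, and $i=0,1$, the proportion of $g\in D_k$ with $gx\in Z_n^i$ and $H_{g,2k}(F(x))=F(gx)$ is at least
\begin{equation}\label{E:votes}
\mathbb E_k\one_{Z_n^i}(\si x)-2\cdot2^{-k}.
\end{equation}

Let $n\in F(\si x)$. Then $\si x\in Z_n^1$. By (iii), the quantity \eqref{E:votes} for $i=1$ tends to $1$ as $k\to\infty$. Hence $n\in\Psi(F(x))$.

Let $n\notin F(\si x)$ and let $n$ be sufficiently large. Then $\si x\in Z_n^0$. By (iv), the quantity \eqref{E:votes} for $i=0$ is greater than $2^{-n}$ for every $k\ge n$. So, for every $k\ge n$, we have $n\notin H_{g,2k}(F(x))$ for a proportion greater than $2^{-n}$ of $g\in D_k$. Hence $n\notin\Psi(F(x))$.

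Thus $\Psi(F(x))$ and $F(\si x)$ differ by a finite set, and $F(\si x)\le_e F(x)$ for almost every $x\in A\cap\si^{-1}A$. The same argument for the recursive element $\si^{-1}$ gives $F(\si^{-1}z)\le_e F(z)$ for almost every $z\in A\cap\si A$. Putting $z=\si x$, we obtain $F(\si x)\equiv_e F(x)$ for almost every $x\in A\cap\si^{-1}A$. This set has measure at least $9/10$.
\end{proof}

\section{Decoding of a column}\label{S:decoding}

We work with the double action on $M$, and $\mu$ now denotes the measure on $M$. Put $\chi(x)=x(1,1)$. For $u\in\bbF$ and $g\in\bbF\sm\{1\}$, regarded as elements of $G_0$, we have $\chi(gu\cdot x)=x(gu,1)$ and $\chi(g\theta u\cdot x)=x(gu,1)+x(u,1)$. Therefore
\begin{equation}\label{E:linear}
x(u,1)=\chi(gu\cdot x)+\chi(g\theta u\cdot x).
\end{equation}
So it is enough to read the single bit $\chi$ correctly at most points of the orbit of $x$.

\begin{proof}[{\bf Proof of Proposition~\ref{P:column}}]
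By the Luzin--Novikov theorem, $M$ has a partition into Borel sets $M_m$, $m\in\om$, on each of which $f$ is injective. For $x\in M_m$ we prefix $m$ zeros and a one to $f(x)$. This does not change Turing degrees, so we may assume that $f$ is injective.

Disjoint Borel subsets of $M$ then have disjoint Borel images under $f$. By regularity of the image measure on $\cC$, we get the following.
\begin{itemize}
\item[$(*)$] For every Borel $e\colon M\to\om$ and every $\kappa>0$ there are $l\in\om$ and $e'\colon2^l\to\om$ such that $e(x)=e'(f(x)|l)$ outside a set of measure at most $\kappa$.
\end{itemize}

Fix $\de\in(0,1/40]$, and take $Q$ and $\ep$ from Proposition~\ref{P:uniform}. Put $F(x)=\graph f(x)$. For $q\in Q$ let $e(x)$ be the least index with $\Psi_{e(x)}(F(x))=F(q\cdot x)$, and apply $(*)$ with $\kappa=\ep$. The enumeration operator
\[
h_q(Y)=\bigcup\bigl\{\Psi_{e'(s)}(Y)\set s\in2^l,\ \graph s\su Y\bigr\}
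\]
satisfies $\mu(\Err(h_q,q))\le\ep$. So Proposition~\ref{P:uniform} provides $A$ and $H_{g,j}$.

By $(*)$ there are also $m\in\om$ and $\chi'\colon2^m\to\{0,1\}$ such that the set
\[
B=\{z\in A\set\chi(z)=\chi'(f(z)|m)\}
\]
has measure at least $1-2\de\ge19/20$. For $w\in G_0$ and $n\in\om$ we define a partial value $r_x(w,n)$, recursively in $f(x)$, as follows. We enumerate $H_{w,n}(F(x))$ until the graph of some $s\in2^m$ has appeared, and we output $\chi'(s)$ for the first such $s$. Then
\begin{equation}\label{E:reading}
r_x(w,n)=\chi(w\cdot x)\quad\text{whenever }w\cdot x\in B\text{ and }x\notin\Err(H_{w,n},w).
\end{equation}

Let $(u_n)_{n\in\om}$ be a recursive enumeration of $\bbF$ without repetitions, and let $C_n=(a,a^2,ab)^{n+1}$ be considered as a list in $G_0$. All its entries lie in $\bbF\sm\{1\}$, and $\sum_n\|C_n\|^2<\infty$ by Lemma~\ref{L:gap}. For $x\in A$ and $n\in\om$ consider the following conditions on $g\in C_n$:
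\begin{enumerate}[(i)]
\item $gu_n\cdot x\notin B$,
\item $g\theta u_n\cdot x\notin B$,
\item $w\cdot x\in A$ and $x\in\Err(H_{w,n},w)$ for some $w\in\{gu_n,g\theta u_n\}$.
\end{enumerate}
By Lemma~\ref{L:sampling} and invariance of $\mu$, the set of $x$ for which (i) holds for at least $1/10$ of the entries has measure at most $20\|C_n\|^2$. The same is true for (ii). For (iii), Markov's inequality gives the bound $20\cdot2^{-n}$. By the Borel--Cantelli lemma, for almost every $x\in A$ and all sufficiently large $n$, more than $7/10$ of the entries $g\in C_n$ satisfy none of (i)--(iii). By \eqref{E:linear} and \eqref{E:reading}, these entries satisfy
\[
r_x(gu_n,n)+r_x(g\theta u_n,n)=x(u_n,1)\pmod 2.
\]

Given $n$, we compute the left-hand side for all $g\in C_n$ in parallel, and we wait until more than half of the computations have returned the same value. For all but finitely many $n$ this procedure halts with the value $x(u_n,1)$. Hence $u\mapsto x(u,1)$ is recursive in $f(x)$ for almost every $x\in A$. Since $\mu(A)\ge1-\de$ and $\de$ was arbitrarily small, the proposition follows.
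\end{proof}

\end{document}
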